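\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}

\newcommand{\shO}{\mathscr{O}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lct}{\operatorname{lct}}

\begin{document}

\title{K-stability of complete intersections of arbitrary codimension}
\author{Claude}
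\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smooth Fano complete intersection of dimension $n$, degree $d$, and index $r$ is K-stable whenever $2r\leq (n-5\sqrt{n})\,d^{-2/n}$. In large dimension this covers every multidegree if $r\leq n/7$, and all indices up to $(\frac12-\epsilon)n$ if the codimension is a small fraction of $n$. The proof rests on a vanishing theorem for linear systems that grow slowly under multiplication by linear forms.
\end{abstract}

\maketitle

\section{Introduction}

Let $X\subseteq\PP^N$ be a smooth complex complete intersection of dimension $n$, cut out by $c\geq 1$ equations of degrees $d_1,\ldots,d_c\geq 2$. If $H$ is the hyperplane class, then $-K_X\sim rH$, where $r=n+1-\sum_i(d_i-1)$. When $r>0$, the variety $X$ is Fano, of index $r$. A folklore conjecture predicts that every such $X$ is K-stable, unless it is a quadric; see \cite[Conjectures~1.1 and 1.2]{CDD}, and also \cite[Problem~6]{XZ} for hypersurfaces. By \cite{CDS} and \cite{Tian}, K-stability implies that $X$ carries a K\"ahler--Einstein metric.

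The conjecture holds for the \emph{general} member of each family \cite{CDD}. Most results that apply to \emph{every} smooth member concern hypersurfaces. These are K-stable for $r=1$ \cite{Fujita}, for $r=2$ \cite{AZ1}, and for $n\geq r^3$ \cite{AZ2}. Liu and Xu \cite{LX} recently reached the range $n\geq 2r-4$, and also treated all cubics and quartics (we refer to their paper for the other proofs in the cubic case). For $c\geq 2$, apart from intersections of two quadrics \cite{AGP}, the families for which the conjecture is known all have index one. They are those with $n\geq 10c$ \cite{Zhuang}, those of type $(2,n)$ \cite{Hu}, and the intersections of three quadrics in $\PP^6$ \cite{AZ2}. One difficulty is that the multiplicity bounds of Pukhlikov and Suzuki \cite{Pukhlikov}, \cite{Suzuki}, which are the usual starting point, get weaker as the codimension grows.

In this paper we prove the conjecture in a range of indices that is linear in $n$, with no restriction on the codimension. Writing $d=d_1\cdots d_c$, we show in Theorem~\ref{main} that
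$$2r\leq (n-5\sqrt{n})\cdot d^{-2/n}\quad\Longrightarrow\quad X\ \text{is uniformly K-stable}.$$
In particular, $X$ is K-stable in each of the following situations (see Corollary~\ref{ranges}):
\begin{enumerate}
\item[i)] $r\leq n/7$ and $n\geq 7000$, for an arbitrary multidegree.
\item[ii)] $r\leq(\frac12-\epsilon)n$ and $c\leq\eta n$, where $\eta>0$ only depends on $\epsilon>0$.
\end{enumerate}
Thus the range obtained for hypersurfaces in \cite{LX} persists, asymptotically, for all codimensions $c=o(n)$.

We bound the stability threshold by showing that a certain non-klt locus has small dimension, and then cutting by hyperplanes. This general plan goes back to \cite{dFEM1} and \cite{Zhuang}. What is new is the tool used in both steps. In Section~2 we consider linear systems whose dimension increases only a little when they are multiplied by the linear forms. We show that their Fubini--Study forms, for a suitable choice of basis, satisfy a pointwise trace bound. In Section~3 we deduce a vanishing theorem for the higher cohomology of certain adjoint divisors to which the Kawamata--Viehweg theorem does not apply.

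In Section~4 we compare this with a nonvanishing statement that is specific to complete intersections. The outcome is a substitute for the multiplicity bounds that does not depend on the equations: if $E$ is a divisor over $X$ whose center has dimension $>n/2$, then its log discrepancy and its expected order of vanishing with respect to $H$ satisfy
$$A(E)\geq n\cdot S(E).$$
In Section~5 we apply the vanishing theorem again, in order to bound the regularity of a multiplier ideal, and we obtain the main result.

We do not prove the full conjecture. The method gives nothing for $r\geq n/2$, since it provides no comparable estimate for centers of dimension $\leq n/2$ (see Question~\ref{question}). For hypersurfaces, our range is contained in that of \cite{LX}.

\section{Linear systems of slow growth}

In this section and the next one, $Y$ is a smooth, irreducible, complex projective variety, $H$ is a divisor on $Y$, and $x_0,\ldots,x_N\in H^0(Y,H)$ are sections without common zeros. They need not be linearly independent. Given a divisor $L$ and a subspace $U\subseteq H^0(Y,L)$, we put
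$$U^+=x_0U+\cdots+x_NU\subseteq H^0(Y,L+H).$$
Note that $\dim U^+\geq\dim U$.

\begin{definition}
For a real number $\theta\geq 0$, let $\chi_\theta(U)=(1+\theta)\dim U-\dim U^+$. We say that $U$ is \emph{$\theta$-slow} if $\chi_\theta(U')\leq\chi_\theta(U)$ for every subspace $U'\subseteq U$.
\end{definition}

\begin{remark}[Invariance]\label{invariance}
This property only depends on the linear maps $x_a\colon U\to U^+$. It is thus unaffected if we pull back by a surjective morphism, or if we divide the elements of $U$ by a common factor.
\end{remark}

\begin{lemma}\label{HN}
Every $U$ has a largest $\theta$-slow subspace $U[\theta]$. This is nondecreasing in both $U$ and $\theta$, and
\begin{equation}\label{eq_integral}
\dim U^+-\dim U=\int_0^\infty\dim\big(U/U[\theta]\big)\,d\theta.
\end{equation}
In particular, there are a basis $(s_i)$ of $U$ and numbers $\theta_i\geq 0$ such that $s_i\in U[\theta_i]$ and $\sum_i\theta_i=\dim U^+-\dim U$.
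\end{lemma}

\begin{proof}
We have $(U_1+U_2)^+=U_1^++U_2^+$ and $(U_1\cap U_2)^+\subseteq U_1^+\cap U_2^+$, hence
$$\chi_\theta(U_1+U_2)+\chi_\theta(U_1\cap U_2)\geq\chi_\theta(U_1)+\chi_\theta(U_2).$$
Among the subspaces of $U$ that maximize $\chi_\theta$, let $U[\theta]$ be one of largest dimension. It is $\theta$-slow. If $U_1\subseteq U$ is $\theta$-slow, then the inequality above gives $\chi_\theta(U[\theta]+U_1)\geq\chi_\theta(U[\theta])$, so that $U_1\subseteq U[\theta]$. The monotonicity follows, since a $\theta$-slow space is $\theta'$-slow for all $\theta'\geq\theta$.

The function $g(\theta)=\max_{U'\subseteq U}\chi_\theta(U')$ is continuous and piecewise linear, with slope $\dim U[\theta]$. We have $g(0)=0$, and $g(\theta)=\chi_\theta(U)$ for $\theta\gg0$. This gives (\ref{eq_integral}). For the last assertion, note that being $\theta$-slow is a closed condition on $\theta$, so the filtration $U[\theta]$ is right continuous. We take a basis compatible with this filtration, and let $\theta_i$ be the smallest $\theta$ such that $s_i\in U[\theta]$.
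\end{proof}

We next translate slow growth into a curvature estimate. We use the following case of King's theorem on stable representations of quivers \cite[Proposition~6.5]{King}. Let $X_0,\ldots,X_N\colon U\to U'$ be linear maps between nonzero finite-dimensional complex vector spaces, and let $\rho=\dim U'/\dim U$. Suppose that $\sum_aX_aU=U'$ and that $\dim\sum_aX_aU_1>\rho\dim U_1$ for every proper nonzero subspace $U_1\subset U$. Then $U$ and $U'$ carry Hermitian metrics for which
\begin{equation}\label{eq_King}
\sum_aX_aX_a^*={\rm id}_{U'}\quad\text{and}\quad\sum_aX_a^*X_a=\rho\cdot{\rm id}_U.
\end{equation}

Let $\alpha=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial\log\sum_a|x_a|^2$. This is a smooth semipositive form in $c_1(H)$. If $\omega$ is a positive definite $(1,1)$-form at a point, then $\tr_\omega\alpha$ denotes the sum of the eigenvalues of $\alpha$ with respect to $\omega$.

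\begin{proposition}\label{trace}
Suppose that $U\subseteq H^0(Y,L)$ is $\theta$-slow and base-point free. For every $\epsilon>0$, there is a smooth semipositive form $\beta\in c_1(L)$ with the following property: for every $y\in Y$ and every positive definite $(1,1)$-form $\omega$ at $y$ such that $\omega\geq\alpha+\beta$, we have
$$\tr_\omega\alpha\leq\theta+\epsilon.$$
\end{proposition}

\begin{proof}
We first choose a metric on $U$. Define a chain $0=U_0\subset U_1\subset\cdots\subset U_l=U$ inductively. Among the subspaces $U_i$ of $U$ that strictly contain $U_{i-1}$ and minimize
$$\rho_i=\frac{\dim(U_i^+/U_{i-1}^+)}{\dim(U_i/U_{i-1})},$$
we take one of smallest dimension. We then have $1\leq\rho_1\leq\cdots\leq\rho_l$, and $\rho_l\leq1+\theta$ because $U$ is $\theta$-slow. By construction, the maps $U_i/U_{i-1}\to U_i^+/U_{i-1}^+$ induced by the $x_a$ satisfy the hypothesis of King's theorem. We endow these quotients with metrics as in (\ref{eq_King}).

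Split the filtrations on $U$ and $U^+$, declare the summands to be orthogonal, and multiply the metrics on the two $i$th summands by $t^i$. Let $X_a\colon U\to U^+$ be multiplication by $x_a$. As $t\to\infty$, the off-diagonal blocks of $X_a$ tend to $0$ in norm, while the diagonal blocks do not change. Given $\eta\in(0,1)$, we can thus arrange that
\begin{equation}\label{eq_almost}
\sum_aX_aX_a^*\geq 1-\eta\quad\text{and}\quad\sum_aX_a^*X_a\leq1+\theta+\eta.
\end{equation}
We choose $\eta$ such that $(1+\theta+\eta)/(1-\eta)\leq1+\theta+\epsilon$, and we put $\beta=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial\log\sum_j|u_j|^2$, where $(u_j)$ is an orthonormal basis of $U$.

Let $V=\CC^{N+1}$, with its standard orthonormal basis $(e_a)$, and define $\varphi\colon V\otimes U\to U^+$ by $\varphi(e_a\otimes u)=x_au$. Let $P$ be the orthogonal projection onto $(\ker\varphi)^\perp$. The first inequality in (\ref{eq_almost}) says that $\varphi\varphi^*\geq1-\eta$, hence $(1-\eta)P\leq\varphi^*\varphi$. If $u\in U$ is a unit vector and $Q$ is the orthogonal projection onto $V\otimes u$, it follows that
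\begin{equation}\label{eq_PQ}
\tr(QP)\leq\frac{1}{1-\eta}\sum_a\|X_au\|^2\leq1+\theta+\epsilon.
\end{equation}
The metrics give an antilinear isometry between $V\otimes U$ and $V^*\otimes U^*$, which takes $(\ker\varphi)^\perp$ to the annihilator $\mathcal E$ of $\ker\varphi$. Therefore (\ref{eq_PQ}) also holds when $P$ is the projection onto $\mathcal E$ and $Q$ is the projection onto $V^*\otimes g$, for a unit vector $g\in U^*$. From now on we use it in this form.

After trivializing $H$ and $L$ near $y$, evaluation of sections gives nowhere vanishing holomorphic maps $f$ and $g$, with values in $V^*$ and $U^*$, respectively. The map $f\otimes g$ takes values in $\mathcal E$. We multiply $f$ and $g$ by invertible holomorphic functions so that, at $y$, each of them has norm $1$ and is orthogonal to its first derivatives. Up to a common normalizing constant, the Hermitian forms attached to $\alpha$ and $\beta$ on $T_yY$ are then $\xi\mapsto\|\partial_\xi f\|^2$ and $\xi\mapsto\|\partial_\xi g\|^2$. Consider the linear map
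$$T\colon\CC\oplus T_yY\to\mathcal E,\qquad T(z,\xi)=z\,f\otimes g+\partial_\xi f\otimes g+f\otimes\partial_\xi g,$$
with everything evaluated at $y$. The three terms are mutually orthogonal. Since $\omega\geq\alpha+\beta$, the map $T$ has norm $\leq1$ when $T_yY$ carries the metric $\omega$. Hence $TT^*\leq P$. If $Q$ is the projection onto $V^*\otimes g(y)$, then $QT(z,\xi)=(zf+\partial_\xi f)\otimes g$, and we conclude that
$$1+\tr_\omega\alpha=\tr(QTT^*)\leq\tr(QP)\leq1+\theta+\epsilon.\qedhere$$
\end{proof}

\begin{corollary}\label{lower}
If $Y$ has dimension $n$, the sections $x_a$ define a closed embedding, and $U\subseteq H^0(Y,mH)$ for some $m\geq 0$, then $U[\theta]=0$ for all $\theta<n/(m+1)$.
\end{corollary}

\begin{proof}
Suppose that $U[\theta]\neq0$. On a resolution of its base locus, it defines a base-point free $\theta$-slow subspace of $H^0(mH-Z)$, with $Z$ effective. We apply Proposition~\ref{trace} with $\omega=\alpha+\beta$, on the dense open set where $\alpha$ is positive. This gives $n\,\alpha\wedge\omega^{n-1}\leq(\theta+\epsilon)\,\omega^n$. The class $\Lambda=(m+1)H-Z$ of $\omega$ is nef, so by integrating we obtain
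$$n(H\cdot\Lambda^{n-1})\leq(\theta+\epsilon)(\Lambda^n)\leq(\theta+\epsilon)(m+1)(H\cdot\Lambda^{n-1}).$$
Since $(H\cdot\Lambda^{n-1})\geq(H^n)>0$ and $\epsilon$ is arbitrary, we get $\theta\geq n/(m+1)$.
\end{proof}

\begin{remark}[The J-equation]
The equation $\tr_\omega\alpha={\rm const}$ is Donaldson's J-equation \cite{Donaldson}. Finite-dimensional approximations of it by balanced metrics were studied by Dervan and Keller \cite{DK}. Singular solutions in the unstable case were studied by Datar, Mete, and Song \cite{DMS}. Proposition~\ref{trace} is in the spirit of these works, but does not depend on them.
\end{remark}

\section{A vanishing theorem}

We now use the trace bound to obtain vanishing of cohomology. For $j\leq0$, the statement below is a case of the Kawamata--Viehweg theorem. Its point is that one may subtract a multiple of $H$ proportional to the cohomological degree.

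\begin{theorem}\label{vanishing}
For $1\leq i\leq M$, let $U_i\subseteq H^0(Y,L_i)$ be base-point free and $\theta_i$-slow, and suppose that $\frac1M\sum_i\theta_i\leq\theta$. Let $G$ be a $\QQ$-divisor on $Y$ whose fractional part has simple normal crossing support, and such that
$$G\equiv B+\frac sM\sum_{i=1}^M(L_i+H)-jH,$$
where $B$ is a nef and big $\QQ$-divisor and $s,j\in\QQ$, with $s>0$. Then
$$H^q\big(Y,\shO_Y(K_Y+\lceil G\rceil)\big)=0\quad\text{for all $q\geq1$ such that $qs>j\theta$}.$$
\end{theorem}

\begin{proof}
We begin with two standard reductions. By Remark~\ref{invariance}, they preserve the hypothesis on the $U_i$. First, there are a projective birational morphism $\nu\colon Y_1\to Y$, with $Y_1$ smooth, and an effective divisor $F$ such that $\nu^*B-\epsilon F$ is ample for all small $\epsilon>0$. We may assume that $F$, the exceptional locus, and the pull-back of the fractional part of $G$ are supported on a simple normal crossing divisor. The multiplier ideal of $\lceil G\rceil-G$ is trivial, so Local Vanishing \cite[Theorem~9.4.1]{Lazarsfeld} gives
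$$R\nu_*\shO_{Y_1}(K_{Y_1}+\lceil\nu^*G\rceil)=\shO_Y(K_Y+\lceil G\rceil).$$
Since $\lceil\nu^*G-\epsilon F\rceil=\lceil\nu^*G\rceil$ for small $\epsilon$, we may assume that $B$ is ample.

Second, by Kawamata's covering lemma \cite[Theorem~1-1-1]{KMM}, there is a finite surjective morphism $\tau\colon Y'\to Y$, with $Y'$ smooth, such that $\tau^*G$ is integral and $\shO_Y(K_Y+\lceil G\rceil)$ is a direct summand of $\tau_*\shO_{Y'}(K_{Y'}+\tau^*G)$. We may thus also assume that $G$ is integral.

Choose $\epsilon>0$ such that $qs>\max\{j,0\}(\theta+\epsilon)$. Let $\beta_i$ be the form given by Proposition~\ref{trace} for $U_i$, and let $\kappa$ be a K\"ahler form in $\frac1sc_1(B)$. The forms $\omega_i=\alpha+\beta_i+\kappa$ are K\"ahler, and $\tr_{\omega_i}\alpha\leq\theta_i+\epsilon$. Put $\omega=\frac1M\sum_i\omega_i$. Inversion is a convex function on positive definite Hermitian matrices, and $\alpha\geq 0$, hence
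$$\tr_\omega\alpha\leq\frac1M\sum_i\tr_{\omega_i}\alpha\leq\theta+\epsilon.$$

By the $\partial\bar\partial$-lemma, $\shO_Y(G)$ has a Hermitian metric with Chern form $s\omega-j\alpha$. At every point, the sum of any $q$ eigenvalues of this form with respect to $\omega$ is at least
$$qs-\max\{j,0\}(\theta+\epsilon)>0.$$
On forms of type $(\dim Y,q)$, the curvature term in the Bochner--Kodaira--Nakano identity is bounded below by a positive multiple of the sum of the $q$ smallest eigenvalues (see \cite[Chapter~VII]{Demailly}). Hence there are no nonzero harmonic forms of this type with values in $\shO_Y(G)$, which is the assertion.
\end{proof}

\section{Centers of large dimension}

For the rest of the paper, $X\subseteq\PP^N$ is a smooth complete intersection of dimension $n\geq3$ and type $(d_1,\ldots,d_c)$, with all $d_i\geq2$. We do not assume that $X$ is Fano unless we say so. The $x_a$ are the homogeneous coordinates, and $H$ denotes both the hyperplane class and its pull-backs. We put
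$$R_m=H^0\big(X,\shO_X(m)\big),\quad M_m=\dim R_m,\quad\text{and}\quad\gamma_m=(m+1)\left(\frac{M_{m+1}}{M_m}-1\right).$$
Since $M_m$ is eventually a polynomial of degree $n$, we have $\lim_{m\to\infty}\gamma_m=n$. Moreover, $\gamma_m\geq n$ by (\ref{eq_integral}) and Corollary~\ref{lower}.

We recall some notions from \cite{FO} and \cite{BJ}. An \emph{$m$-basis type divisor} is a $\QQ$-divisor of the form $D=\frac{1}{mM_m}\sum_i{\rm div}(s_i)$, where $(s_i)$ is a basis of $R_m$. For a prime divisor $E$ over $X$, let $A(E)$ be its log discrepancy and let $\F^tR_m=\{s\in R_m\mid\ord_E(s)\geq t\}$. The largest value of $\ord_E(D)$, as $D$ varies over the $m$-basis type divisors, is
$$S_m(E)=\frac1{mM_m}\sum_{t\geq1}\dim\F^tR_m,$$
and the limit $S(E)=\lim_{m\to\infty}S_m(E)$ exists and is positive.

We say that $E$ is \emph{large} if its center on $X$ has dimension $>n/2$. We put
$$\delta_m^{\rm large}=\inf_{D,E}\frac{A(E)}{\ord_E(D)},$$
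where $D$ runs over the $m$-basis type divisors and $E$ over the large divisors. This infimum is achieved. Indeed, for a fixed $D$ it is computed by the large divisors on a log resolution. By taking log resolutions in families over a stratification of the variety of bases of $R_m$, we see that only finitely many values occur as $D$ varies.

\begin{theorem}\label{large}
For every $m\geq1$, we have
$$\delta_m^{\rm large}\geq\frac{m}{m+1}\cdot\frac{\gamma_m}{\gamma_m-n+1}.$$
In particular, $\liminf_{m\to\infty}\delta_m^{\rm large}\geq n$, and $A(E)\geq n\cdot S(E)$ for every large divisor $E$.
\end{theorem}

\begin{remark}
A smooth hyperplane section $E$ satisfies $A(E)=(n+1)S(E)$. Hence the constant $n$ is within $1$ of the best possible one.
\end{remark}

The proof uses the equations of $X$ only through the following proposition. The Koszul resolution below is a classical device in the study of complete intersections; see for example \cite{Flenner}.

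\begin{proposition}\label{nonvanishing}
Let $W\subset X$ be an irreducible subvariety of dimension $w$, with $n/2<w<n$. If $\mathcal Q$ is a coherent sheaf supported on $W$ that admits a nonzero morphism to $\shO_W$, then there are integers $p,q\geq1$, with $p+q\geq n$, such that
$$H^q\big(X,\mathcal Q\otimes\omega_X(p)\big)\neq0.$$
\end{proposition}

\begin{proof}
If $\widetilde W\to W$ is a resolution, then the composition
$$H^w(X,\Omega_X^w)\to H^w(W,\Omega_X^w\vert_W)\to H^w(\widetilde W,\Omega^w_{\widetilde W})$$
does not vanish on $c_1(H)^w$. Hence the middle group is nonzero. The functor $H^w$ is right exact on sheaves supported on $W$, and it vanishes on those with smaller support. Since $\mathcal Q\to\shO_W$ is generically surjective, we deduce that $H^w(X,\mathcal Q\otimes\Omega_X^w)\neq0$.

Let $k=n-w$, so that $1\leq k<w$ and $\Omega_X^w\simeq\omega_X\otimes\wedge^kT_X$. The Jacobian matrix of the equations gives an exact sequence of vector bundles
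$$0\to\mathcal T\to\shO_X(1)^{\oplus(N+1)}\to\mathcal N=\bigoplus_{i=1}^c\shO_X(d_i)\to0.$$
By the Euler sequence, $\mathcal T$ surjects onto $T_X$. Therefore $H^w(X,\mathcal Q\otimes\omega_X\otimes\wedge^k\mathcal T)\neq0$. We also have an exact complex of vector bundles
$$0\to\wedge^k\mathcal T\to\mathcal C^0\to\cdots\to\mathcal C^k\to0,\quad\text{where}\quad\mathcal C^i=\wedge^{k-i}\big(\shO_X(1)^{\oplus(N+1)}\big)\otimes{\rm Sym}^i\mathcal N.$$
It stays exact after tensoring with $\mathcal Q\otimes\omega_X$, so $H^{w-i}(X,\mathcal Q\otimes\omega_X\otimes\mathcal C^i)\neq0$ for some $i$ with $0\leq i\leq k$. All the equations have degree at least $2$, hence $\mathcal C^i$ is a direct sum of line bundles $\shO_X(p)$ with $p\geq k+i$. We take $q=w-i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{large}]
We write $\delta=\delta_m^{\rm large}$, $\gamma=\gamma_m$, and $M=M_m$. Suppose that the inequality fails. In terms of $\lambda_0=\frac{m+1}m\delta$, this says that
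\begin{equation}\label{eq_contra}
\gamma-\lambda_0-\lambda_0(\gamma-n)>0.
\end{equation}
In particular, $\lambda_0<\gamma$. We will construct a sheaf $\mathcal Q$ that contradicts Proposition~\ref{nonvanishing}.

\smallskip
\noindent\emph{Step 1: choosing a divisor.} This is the usual tie-breaking argument. Let $D$ be an $m$-basis type divisor that achieves $\delta$, and let $\mu_0\colon Y_0\to X$ be a projective log resolution of $D$. Denote by $E_a$ the exceptional divisors and the components of the strict transform of $D$. Choose small rational numbers $\eta_a>0$ such that $B_0=H-\sum_a\eta_aE_a$ is ample. Consider the large $E_a$ that satisfy $A(E_a)=\delta\cdot\ord_{E_a}(D)$; there is at least one. After perturbing the $\eta_a$, we may assume that exactly one of these, say $E$, maximizes $\eta_a/A(E_a)$. Let $\sigma$ be this maximum, and let $W$ be the center of $E$ on $X$.

For a small rational $\tau>0$, the divisor
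$$\Gamma=(1-\tau\sigma)\,\delta\mu_0^*D+\tau\sum_a\eta_aE_a$$
is effective, and $\Gamma+\tau B_0\equiv c_0H$ for some $c_0\in\QQ$. Moreover,
\begin{equation}\label{eq_tie}
\ord_E(\Gamma)=A(E)\quad\text{and}\quad\ord_F(\Gamma)<A(F)\ \ \text{for every large $F\neq E$}.
\end{equation}
For the $E_a$, this holds by construction. For an arbitrary large $F$, note that every $E_a$ that contains the center of $F$ on $Y_0$ is large. At the generic point of this center, the simple normal crossing divisor $\Gamma-K_{Y_0/X}$ thus has all coefficients $<1$, except for a possible coefficient $1$ along $E$. This implies (\ref{eq_tie}).

\smallskip
\noindent\emph{Step 2: changing the basis.} As in \cite{AZ1}, we exploit the freedom in choosing a basis compatible with $E$. For $t\geq0$, we view $N_t=\F^tR_m/\F^{t+1}R_m$ as a subspace of $H^0\big(E,(mH-tE)\vert_E\big)$. Since $N_t^+\subseteq\F^tR_{m+1}/\F^{t+1}R_{m+1}$, we have
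$$\sum_{t\geq0}(\dim N_t^+-\dim N_t)\leq M_{m+1}-M_m=\frac{\gamma M}{m+1}.$$
We apply Lemma~\ref{HN} on $E$ to each $N_t$, and lift the resulting bases to $R_m$. This gives a basis $s_1,\ldots,s_M$ of $R_m$, integers $t_i=\ord_E(s_i)$, and numbers $\theta_i\geq0$, such that the class of $s_i$ lies in $N_{t_i}[\theta_i]$ and
\begin{equation}\label{eq_average}
\frac1{mM}\sum_it_i=S_m(E),\qquad\frac1M\sum_i\theta_i\leq\frac\gamma{m+1}.
\end{equation}
Let $V_i\subseteq\F^{t_i}R_m$ be the inverse image of $N_{t_i}[\theta_i]$, and let $\mathfrak a_i$ be its base ideal. Note that $s_i\in V_i$ and $\ord_E(\mathfrak a_i)=t_i$.

Let $\mu\colon Y\to X$ be a projective log resolution of the $\mathfrak a_i$ and of $\Gamma$ that dominates $Y_0$, and write $\mathfrak a_i\cdot\shO_Y=\shO_Y(-Z_i)$. We keep the notation $E$ for the strict transform, and $\Gamma$, $B_0$ for the pull-backs. The space $V_i$ generates $\shO_Y(mH-Z_i)$. Its restriction to $E$ is thus a base-point free subspace
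$$U_i\subseteq H^0(E,L_i),\quad\text{where}\quad L_i=(mH-Z_i)\vert_E.$$
It is obtained from $N_{t_i}[\theta_i]$ by pulling back and removing the fixed part, hence it is $\theta_i$-slow.

\smallskip
\noindent\emph{Step 3: the sheaf $\mathcal Q$.} For a small rational $\epsilon>0$, put
$$s=\frac{(1-\epsilon)\delta}m,\qquad\Xi=\epsilon\Gamma+\frac sM\sum_iZ_i,\qquad P=K_{Y/X}-\lfloor\Xi\rfloor.$$
We have $A(E)=\delta\cdot\ord_E(D)\leq\delta S_m(E)\leq A(E)$, so (\ref{eq_tie}) and (\ref{eq_average}) give $\ord_E(\Xi)=A(E)$. If $D'$ is the basis type divisor defined by the $s_i$, then $\frac1{mM}\sum_iZ_i\leq\mu^*D'$. By (\ref{eq_tie}) and the definition of $\delta$, it follows that $\ord_F(\Xi)<A(F)$ for every large prime divisor $F\neq E$ on $Y$. Hence $P$ has coefficient $-1$ along $E$, and nonnegative coefficients along all the other large divisors. In addition, $P+E\leq K_{Y/X}$.

We deduce that $\J'=\mu_*\shO_Y(P+E)$ is an ideal sheaf that is trivial at the generic point of $W$, while $\J=\mu_*\shO_Y(P)$ is contained in the ideal of $W$. The divisor $-\Xi$ is $\mu$-nef, so $R^1\mu_*\shO_Y(P)=0$ by relative Kawamata--Viehweg vanishing. Therefore
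$$\mathcal Q:=\mu_*\shO_E(P+E)\simeq\J'/\J$$
is supported on $W$ and has a nonzero morphism to $\shO_W$.

\smallskip
\noindent\emph{Step 4: vanishing.} Given an integer $p$, let $G=(pH-\Xi)\vert_E$, where $E\vert_E$ and $H\vert_E$ are represented by integral divisors. Since $\ord_E(\Xi)$ is an integer, the fractional part of $G$ has simple normal crossing support. By adjunction,
$$K_E+\lceil G\rceil\sim(\mu^*K_X+pH+P+E)\vert_E.$$
If $\lambda=(m+1)s=(1-\epsilon)\lambda_0$, then
$$G\equiv\epsilon\tau B_0\vert_E+\frac sM\sum_i(L_i+H)-(\lambda+\epsilon c_0-p)H,$$
and $B_0\vert_E$ is nef and big. By Theorem~\ref{vanishing} and (\ref{eq_average}), we have $H^q\big(E,\shO_E(K_E+\lceil G\rceil)\big)=0$ whenever $q\geq1$ and
\begin{equation}\label{eq_condition}
q\lambda>(\lambda+\epsilon c_0-p)\gamma.
\end{equation}
For $p\gg0$, this holds for all $q\geq1$. Hence the higher direct images of $\shO_E(P+E)$ on $X$ vanish \cite[Lemma~4.3.10]{Lazarsfeld}. It follows that $H^q\big(X,\mathcal Q\otimes\omega_X(p)\big)=0$ for all $p$ and all $q\geq1$ that satisfy (\ref{eq_condition}).

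Suppose now that $p,q\geq1$ and $p+q\geq n$. Since $\lambda<\gamma$, we have
$$q\lambda-(\lambda-p)\gamma\geq p(\gamma-\lambda)-\lambda(\gamma-n)\geq\gamma-\lambda-\lambda(\gamma-n).$$
By (\ref{eq_contra}), the right-hand side exceeds $\epsilon c_0\gamma$ if $\epsilon$ is small enough. Thus (\ref{eq_condition}) holds for all such $p$ and $q$, contradicting Proposition~\ref{nonvanishing}.

The last assertions of the theorem follow by letting $m\to\infty$, since $A(E)\geq\delta_m^{\rm large}S_m(E)$ for every large $E$.
\end{proof}

\section{The stability threshold}

We now turn to arbitrary centers. The \emph{stability threshold} of $(X,H)$ is
$$\delta(X,H)=\inf_E\frac{A(E)}{S(E)},$$
the infimum being over all prime divisors $E$ over $X$. If $-K_X\sim rH$ with $r>0$, then $X$ is uniformly K-stable if and only if $\delta(X,H)>r$; see \cite{FO} and \cite{BJ}. We put
$$d=\prod_{i=1}^cd_i,\qquad e=\sum_{i=1}^c(d_i-1),\qquad\text{and}\qquad\ell=\frac n2\,d^{-2/n},$$
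so that $\omega_X\simeq\shO_X(e-n-1)$.

The following lemma is a standard consequence of an inequality of de Fernex, Ein, and Musta\c{t}\u{a} \cite{dFEM2}. This says that if an ideal $\mathfrak a$ defines a scheme supported at a point of a smooth $k$-dimensional variety, then its Samuel multiplicity is at least $k^k/\lct(\mathfrak a)^k$.

\begin{lemma}\label{bezout}
Let $\J$ be an ideal on $X$ whose zero-locus has dimension $\leq n/2$. If $\J(a)$ is globally generated for some $a\geq1$, then $\ord_E(\J)\leq\frac a\ell A(E)$ for every prime divisor $E$ over $X$.
\end{lemma}

\begin{proof}
We need to show that $\lct_x(\J)\geq\ell/a$ for every point $x$ in the zero-locus of $\J$. Let $k=\lceil n/2\rceil$, and let $X'$ be the intersection of $X$ with $n-k$ general hyperplanes through $x$. Then $X'$ is smooth at $x$, of dimension $k$, and $x$ is an isolated zero of $\J\cdot\shO_{X'}$. It is therefore an isolated common zero on $X'$ of $k$ general linear combinations of the sections generating $\J(a)$. By B\'ezout's theorem, the Samuel multiplicity of $\J\cdot\shO_{X',x}$ is at most $da^k$. Log canonical thresholds do not increase under restriction to smooth subvarieties \cite[\S9.5]{Lazarsfeld}, hence
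$$\lct_x(\J)\geq\lct_x(\J\cdot\shO_{X'})\geq\frac{k\,d^{-1/k}}a\geq\frac\ell a.\qedhere$$
\end{proof}

\begin{theorem}\label{delta}
For every integer $b\geq2$, we have
$$\delta(X,H)\geq\left(1-\frac1b\right)\frac{n\ell}{\ell+e+b-1}.$$
\end{theorem}

\begin{proof}
We fix a prime divisor $E$ over $X$, a number $\epsilon\in(0,1)$, and rational numbers $0<\lambda<\lambda'<n$. Let
$$w_m=\sum_{t\geq1}\dim\F^tR_m=mM_mS_m(E).$$
The sequence $w_m/m^{n+1}$ has a finite positive limit. Hence there are arbitrarily large $m$ such that
\begin{equation}\label{eq_good_m}
w_{m+1}\leq\left(1+\frac{n+1+\epsilon}{m+1}\right)w_m.
\end{equation}
We only consider such $m$.

We first replace the filtration $\F^\bullet R_m$ by one whose terms grow slowly. Let $\theta=\frac{n+b}{m+1}$ and put $V^t=(\F^tR_m)[\theta]$ for $t\geq0$. These spaces decrease with $t$. We have $(\F^tR_m)^+\subseteq\F^tR_{m+1}$, so it follows from (\ref{eq_integral}) and Corollary~\ref{lower} that
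\begin{equation}\label{eq_loss}
\frac b{m+1}\dim(\F^tR_m/V^t)\leq\dim\F^tR_{m+1}-\left(1+\frac n{m+1}\right)\dim\F^tR_m.
\end{equation}
Let $M=\dim V^0$. For $t=0$, the inequality says that $b(M_m-M)\leq(\gamma_m-n)M_m$, hence $M/M_m\to1$ as $m\to\infty$. By summing (\ref{eq_loss}) over $t\geq1$ and using (\ref{eq_good_m}), we get
\begin{equation}\label{eq_weight}
\sum_{t\geq1}\dim V^t\geq\left(1-\frac{1+\epsilon}b\right)w_m.
\end{equation}

Choose a basis $s_1,\ldots,s_M$ of $V^0$ compatible with the $V^t$, and let $t_i$ be the largest $t$ such that $s_i\in V^t$. Then $\sum_it_i$ is the left-hand side of (\ref{eq_weight}). Let $\mathfrak a_i$ be the base ideal of $V^{t_i}$. Take a projective log resolution $\mu\colon Y\to X$ of these ideals on which $E$ appears, and write $\mathfrak a_i\cdot\shO_Y=\shO_Y(-Z_i)$. We put
$$s=\frac\lambda{m+1},\qquad\Xi=\frac sM\sum_iZ_i,\qquad\J=\mu_*\shO_Y(K_{Y/X}-\lfloor\Xi\rfloor).$$
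Thus $\J$ is the multiplier ideal of $(\mathfrak a_1\cdots\mathfrak a_M)^{s/M}$. Since $\ord_E(\mathfrak a_i)\geq t_i$ and $M\leq M_m$, it follows from (\ref{eq_weight}) that
\begin{equation}\label{eq_order}
\ord_E(\J)\geq\ord_E(\Xi)-A(E)\geq\frac{\lambda m}{m+1}\left(1-\frac{1+\epsilon}b\right)S_m(E)-A(E).
\end{equation}

We next check that for $m\gg0$ the zero-locus of $\J$ has dimension $\leq n/2$. Extend the $s_i$ to a basis of $R_m$, and let $D$ be the corresponding basis type divisor. For $m\gg0$ we have $s/M\leq\lambda'/(mM_m)$, hence $\Xi\leq\lambda'\mu^*D$. By Theorem~\ref{large}, we also have $\lambda'<\delta_m^{\rm large}$ for $m\gg0$. Therefore $K_{Y/X}-\lfloor\Xi\rfloor$ has a nonnegative coefficient along every large divisor, which gives the claim.

Finally, we bound the regularity of $\J$. The space $V^{t_i}$ defines a base-point free $\theta$-slow subspace of $H^0(Y,L_i)$, where $L_i=mH-Z_i$. For $1\leq q\leq n$, let $p=n+b-q$. For every rational $\eta>0$, we can write
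$$pH-\Xi\equiv\eta H+\frac sM\sum_i(L_i+H)-(\lambda+\eta-p)H,$$
and $\eta H$ is nef and big. Since
$$q\lambda-(\lambda-p)(n+b)=p(n+b-\lambda)>0,$$
we have $qs>(\lambda+\eta-p)\theta$ for small $\eta$. Theorem~\ref{vanishing} and Local Vanishing now give
$$H^q\big(X,\J\otimes\omega_X(n+b-q)\big)=0\quad\text{for all}\quad q\geq1.$$
This says that $\J\otimes\omega_X(n+b)\simeq\J(e+b-1)$ is $0$-regular in the sense of Castelnuovo and Mumford. In particular, it is globally generated.

We may thus apply Lemma~\ref{bezout} with $a=e+b-1$. We combine its conclusion with (\ref{eq_order}), and then let $m\to\infty$, $\epsilon\to0$, and $\lambda\to n$. This gives
$$n\left(1-\frac1b\right)S(E)\leq\left(1+\frac{e+b-1}\ell\right)A(E),$$
as required.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $X$ be a smooth Fano complete intersection of dimension $n$, degree $d\geq2$, and index $r$. If
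$$2r\leq(n-5\sqrt n)\cdot d^{-2/n},$$
then $X$ is uniformly K-stable. In particular, it admits a K\"ahler--Einstein metric.
\end{theorem}

\begin{proof}
The hypothesis forces $n>25$, and it can be rewritten as $\ell-r\geq5\ell/\sqrt n$. In particular, $r<\ell<n/2$. Since $e=n+1-r$, the lower bound in Theorem~\ref{delta} is larger than $r$ precisely when
$$(\ell-r)(n-r)>\frac{n\ell}b+rb.$$
The left-hand side is larger than $\frac52\ell\sqrt n$. For $b=\lceil\sqrt n\rceil$, the right-hand side is at most $\ell(2\sqrt n+1)$, which is less than $\frac52\ell\sqrt n$. Hence $\delta(X,H)>r$. The last assertion follows from \cite{CDS} and \cite{Tian}.
\end{proof}

\begin{corollary}\label{ranges}
Let $X$ be a smooth Fano complete intersection of dimension $n$ and index $r$, defined by $c\geq1$ equations of degree at least $2$.
\begin{enumerate}
\item[i)] If $n\geq7000$ and $r\leq n/7$, then $X$ is uniformly K-stable.
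\item[ii)] For every $\epsilon>0$ there is $\eta>0$, only depending on $\epsilon$, such that $X$ is uniformly K-stable whenever $c\leq\eta n$ and $r\leq(\frac12-\epsilon)n$.
\end{enumerate}
\end{corollary}

\begin{proof}
Since $d_i\leq2^{d_i-1}$, we have $d\leq2^e=2^{n+1-r}$. The function $x\mapsto x\,4^{1-x}$ is increasing on $[0,\frac12]$. Under the assumptions in i), we thus have
$$\frac{2r}n\,d^{2/n}\leq\frac27\cdot4^{6/7}\cdot4^{1/n}<0.94<1-\frac5{\sqrt n},$$
and Theorem~\ref{main} applies.

For ii), the inequality between the arithmetic and geometric means gives $d\leq(1+e/c)^c\leq(1+n/c)^c$. The function $x\mapsto(1+1/x)^x$ is increasing, hence $c\leq\eta n$ implies $d^{2/n}\leq(1+1/\eta)^{2\eta}$. It also implies $n\geq1/\eta$. It is therefore enough to choose $\eta$ such that
$$(1-2\epsilon)(1+1/\eta)^{2\eta}\leq1-5\sqrt\eta,$$
and this holds for all small $\eta>0$.
\end{proof}

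\begin{example}[Intersections of quadrics]
A smooth $n$-dimensional complete intersection of $c\leq n$ quadrics has index $n+1-c$. By Corollary~\ref{ranges}, it is K-stable if $n\geq7000$ and $c\geq\frac67n+1$.
\end{example}

\begin{example}[Small codimension]
If $c\leq n/100$, then $d^{2/n}\leq101^{1/50}<1.1$. Hence for $n\gg0$, every smooth Fano complete intersection of such codimension, and of index $r\leq0.45\,n$, is K-stable.
\end{example}

The restriction to indices below $n/2$ comes from Proposition~\ref{nonvanishing}. Its hypothesis on the dimension cannot be relaxed, since a smooth complete intersection may contain a linear space of dimension $\lfloor n/2\rfloor$. This leaves the following problem.

\begin{question}\label{question}
Is there an absolute constant $C$ such that
$$A(E)\geq n\left(1-\frac{Cc}w\right)S(E)$$
for every prime divisor $E$ over $X$ whose center has dimension $w\geq1$?
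\end{question}

\end{document}
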